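\documentclass{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsmath,amsthm,bbold,enumitem}
\setlist[enumerate]{label=\rm(\alph*),wide,labelindent=0pt}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\swapnumbers
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Thm}[equation]{Theorem}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Hyp}[equation]{Hypothesis}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Rec}[equation]{Recollection}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Sym}{Sym}
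\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ver}{Ver}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\unit}{\mathbb{1}}
\newcommand{\potimes}[1]{^{\otimes #1}}
\newcommand{\xto}[1]{\xrightarrow{#1}}

\begin{document}

\title{Fields and residue fields in tensor-triangular geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for the tensor-triangular fields of Balmer, Krause and Stevenson: the block of the unit is either semisimple or shaped like the stable module category of a cyclic group of prime order.
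We use it to settle the existence problem for residue fields in stable homotopy theory and in modular representation theory.
For spectra, the primes without a residue field are exactly those of finite positive height at~$2$.
For a finite group over a perfect field, only finitely many primes have a residue field, and we list them.
It follows that tensor-triangular fields fail to detect nilpotence in both subjects.
\end{abstract}

\subjclass[2020]{18G80; 18M05, 20C20, 55P42}
\keywords{tensor-triangular field, residue field, Verlinde category, patch topology, detection of nilpotence}

\maketitle

%------------------------------------------------------------------------------
\section{Introduction}
\label{sec:intro}

A morphism of perfect complexes over a commutative ring is $\otimes$-nilpotent if it vanishes over every residue field~\cite{Tho97}.
Balmer and Gallauer~\cite{BG25} have isolated the geometry behind results of this kind.
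They show that a family of tt-functors out of a rigid tt-category detects $\otimes$-nilpotence, among morphisms that are nilpotent on their cones, exactly when the primes it reaches are dense in the patch topology.
It remains to produce such families, and the obvious thing to ask for is a residue field at every prime.
This problem goes back to~\cite[\S\,4.3]{Bal10a}.
Balmer, Krause and Stevenson~\cite{BKS19} gave it the following precise form, in which `big' stands for rigidly-compactly generated.

\begin{Def}
\label{Def:field}
A non-zero big tt-category~$\cF$ is a \emph{tt-field} if every object is a coproduct of compact objects and $X\otimes-$ is faithful for every~$X\neq0$.
Let $\cT$ be a big tt-category.
A \emph{residue field} for a prime $\cP\in\Spc(\cT^c)$ is a coproduct-preserving tt-functor $\Phi\colon\cT\to\cF$ to a tt-field such that $\cP=\cT^c\cap\Ker(\Phi)$.
\end{Def}

Graded modules over a graded field form a tt-field.
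So does the stable module category $\Stab(kC_p)$ of the cyclic group of order~$p$ in characteristic~$p$, although it is not semisimple for odd~$p$; see~\cite[\S\,5]{BKS19}.
Topology and representation theory supply natural functors to these categories, and both supplies have a defect.
Morava $K$-theories are not \emph{symmetric} monoidal at the prime~$2$, and the $\pi$-points of a finite group~\cite{FP07} are in general not monoidal at all.
One may hope that other functors, to fields yet to be discovered, would do the job.
To decide this we need to know what an arbitrary tt-field looks like.
That is our main result, proved in Section~\ref{sec:structure}.

\begin{Thm}
\label{Thm:structure}
Let $\cK=\cF^c$ be the compact part of a tt-field, and let $p\ge0$ be the residue characteristic of the local ring~$\End(\unit)$.
The $\otimes$-nilpotent morphisms form an ideal~$\cN$ of~$\cK$, and there is an integer $h\ge2$, equal to $2$, $3$ or~$p$, with the following properties.
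\begin{enumerate}
\item
The $\otimes$-ideals of morphisms in~$\cK$ are precisely
\[
\cK=\cN^0\supsetneq\cN\supsetneq\cdots\supsetneq\cN^{h-1}=0.
\]
Of any two morphisms $x\to\unit$ and $y\to\unit$ in~$\cK$, one factors through the other.
\smallbreak
\item
There are an invertible object~$\omega$ and indecomposable objects $\unit=v_0,\ldots,v_{h-2}$ such that, setting $v_{h-1}=0$, we have
\begin{align*}
v_1\otimes v_n&\cong v_{n+1}\oplus(\omega\otimes v_{n-1})&&\text{for }1\le n\le h-2,\\
(\cN^n/\cN^{n+1})(x,y)&\cong(\cK/\cN)(x,v_n\otimes y)&&\text{for }0\le n\le h-2\text{ and }x,y\in\cK.
\end{align*}
The finite sums of the objects $\omega\potimes{a}\otimes v_n$, for $a\in\mathbf{Z}$, form a tensor subcategory which is a direct factor of the triangulated category~$\cK$.
\smallbreak
\item
If dimension is additive on exact triangles, then $h=2$ or $h=p$.
\smallbreak
\item
If $\cK$ has moderate growth, then $\cK/\cN$ is a semisimple abelian category.
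\end{enumerate}
\end{Thm}

Here \emph{moderate growth} means that for each object~$x$ the length of $\End(x\potimes{n})$ over $\End(\unit)$ grows at most exponentially with~$n$.
The hypothesis of~(c) holds whenever $\cF$ comes from a stable symmetric monoidal model category~\cite{May01}.
Thus, in characteristic $0$ or~$2$, a tt-field of moderate growth with a model is semisimple.
Parts (a) and~(b) need no hypothesis.
For $\Stab(kC_p)$ one has $h=p$, and $v_n$ is the Jordan block of size~$n+1$.
The theorem says that the unit of every tt-field sits in this configuration, for one of the primes $2$, $3$ or~$p$.

\smallbreak
With the possible targets under control, we solve the existence problem in the two examples above.
Recall from~\cite{HS98,Bal10b} that the primes of the category~$\SH^c$ of finite spectra are the kernels $\cP_{p,n}$ of the Morava $K$-theories $K(n)$ at the various prime numbers~$p$, for $0\le n\le\infty$.

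\begin{Thm}
\label{Thm:spectra}
The prime $\cP_{p,n}$ has a residue field if and only if $p$ is odd or $n\in\{0,\infty\}$.
\end{Thm}

Let $G$ be a finite group and $k$ a field of characteristic~$p>0$.
The spectrum of $\stab(kG)=\Stab(kG)^c$ is $\Proj H^*(G,k)$, by~\cite{BCR97,Bal10b}.
For a non-trivial elementary abelian $p$-subgroup $E\le G$, let $\cP(E)$ be the image in this space of the generic point of $\Proj H^*(E,k)$.

\begin{Thm}
\label{Thm:groups}
Suppose that $k$ is perfect.
A prime of $\stab(kG)$ has a residue field if and only if it is of the form~$\cP(E)$, where either $E$ has order~$p$, or $p=2$ and $E$ is any non-trivial elementary abelian $2$-subgroup.
\end{Thm}

In representation theory residue fields are therefore the exception.
They are too scarce even for the purposes of~\cite{BG25}:

\begin{Cor}
\label{Cor:density}
Let $\cT$ be $\SH$, or $\Stab(kG)$ with $k$ perfect and $G$ of $p$-rank at least two.
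The primes of~$\cT^c$ with a residue field are not patch-dense, and no family of coproduct-preserving tt-functors from~$\cT$ to tt-fields detects $\otimes$-nilpotence in~$\cT^c$.
In the second case, some non-projective finite-dimensional module is killed by all such functors.
\end{Cor}

Let us place these results.
Earlier work has circumvented the existence problem by changing the target, either to the abelian homological residue fields of~\cite{BKS19}, computed in our examples by Balmer--Cameron~\cite{BC21}, or to the point-like categories of Barthel--Hyslop--Ramzi~\cite{BHR26}.
The latter authors also show, by free constructions, that points of tt-categories can behave very badly.
What we find is that tt-fields already fall short in the classical examples, for reasons visible in the homotopy category.
Coulembier and Flake~\cite{CF26} have recently tied the closed points of $\Proj H^*(E,\bar{k})$ off the rational hyperplanes to the higher Verlinde categories, which are not semisimple.
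That fits well with Theorem~\ref{Thm:groups}, although we do not use it.

Without the tensor, the closest precedent for Theorem~\ref{Thm:structure} is the theorem of Xiao--Zhu~\cite{XZ05} that locally finite triangulated categories are of Dynkin type.
Our proof combines three known tools: tensoring the almost split sequence of the unit, after Auslander--Carlson~\cite{AC86}; a count in the spirit of the subadditive functions of~\cite{HPR80}; and the fiber functors of Deligne~\cite{Del02} and Coulembier--Etingof--Ostrik~\cite{CEO23}.
The key point is that the block of the unit always has moderate growth, so that these fiber functors are available.

%------------------------------------------------------------------------------
\section{Morphisms to the unit}
\label{sec:unit}

\begin{Rec}
\label{Rec:ideals}
A tt-functor is an exact symmetric monoidal functor; no enhancement is assumed.
Let $\cK$ be an essentially small rigid tt-category.
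We write $x^\vee$ for the dual of~$x$, and $\tr(f)\in\End(\unit)$ for the trace of an endomorphism~$f$.
The \emph{dimension} of~$x$ is the trace of its identity.
We view $\hat{x}=\cK(-,x)$ in the abelian category of additive functors from $\cK^{\mathrm{op}}$ to abelian groups.

A \emph{$\otimes$-ideal of morphisms} is a two-sided ideal~$\cI$ that is stable under tensoring with objects.
It contains $f\colon x\to y$ if and only if it contains the adjoint $x\otimes y^\vee\to\unit$ of~$f$.
The assignment $\cI\mapsto\cI(-,\unit)$ is a bijection from these ideals to the subfunctors of~$\hat{\unit}$.
See~\cite[\S\,6]{AK02} or~\cite[\S\,3]{Cou18}.
\end{Rec}

We shall only use two properties of the compact objects in a tt-field.

\begin{Def}
\label{Def:small}
A \emph{small field} is a non-zero, essentially small, idempotent-complete rigid tt-category~$\cK$ such that:
\begin{enumerate}[label=\rm(F\arabic*)]
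\item The functor $\hat{x}$ has finite length for every $x\in\cK$.
\item For every $x\neq0$ the evaluation $x^\vee\otimes x\to\unit$ is a split epimorphism. Equivalently, $x$ has an endomorphism of trace one.
\end{enumerate}
We do not require the octahedral axiom in a small field, and we never use it.
This will matter in Lemma~\ref{Lem:lift}.
\end{Def}

The next lemma is known; compare~\cite[\S\,5]{BKS19}.

\begin{Lem}
\label{Lem:small}
If $\cF$ is a tt-field then $\cF^c$ is a small field.
\end{Lem}
\begin{proof}
Since every object is a coproduct of compacts, all phantom maps vanish and every object is pure-injective.
By~\cite[\S\,1]{Kra00}, the injective functors on~$\cF^c$ are then exactly the restrictions of the functors $\cF(-,X)$.
These are closed under coproducts, so each $\hat{x}$ is noetherian.
In particular, every subfunctor of~$\hat{x}$ is the image of a morphism $f\colon y\to x$ in~$\cF^c$.
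Take two such morphisms $f,f'$, and let $g,g'$ be the maps from~$x$ to their cones.
Then $f$ factors through~$f'$ if and only if $g'f=0$, if and only if $(g')^\vee$ factors through~$g^\vee$.
A strictly descending chain in~$\hat{x}$ thus gives a strictly ascending chain in~$\widehat{x^\vee}$.
This proves~(F1).

Let $\xi$ be the map from~$\unit$ to the cone of the evaluation of~$x\neq0$.
The evaluation splits after tensoring with~$x$, so $x\otimes\xi=0$.
Faithfulness gives $\xi=0$, which is~(F2).
\end{proof}

\begin{Not}
\label{Not:N}
Until the end of Section~\ref{sec:structure}, we fix a small field~$\cK$.
It is a Krull--Schmidt category by~(F1).
By~(F2), a tensor product of non-zero objects is non-zero, so $\unit$ is indecomposable.
Distinct $\End(y)$-submodules of $\cK(y,x)$ generate distinct subfunctors of~$\hat{x}$, so that
\begin{equation}
\label{eq:length}
\operatorname{length}_{\End(y)}\cK(y,x)\le\operatorname{length}(\hat{x}).
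\end{equation}
Hence $R=\End(\unit)$ is an artinian local ring, over which all the modules $\cK(x,y)\cong\cK(\unit,x^\vee\otimes y)$ have finite length.
Let $\gm$ be its maximal ideal, $\kappa=R/\gm$ its residue field, and $p\ge0$ the characteristic of~$\kappa$.

The morphisms to~$\unit$ that are not split epimorphisms form the unique maximal subfunctor of~$\hat{\unit}$.
Let $\cN$ be the corresponding $\otimes$-ideal.
Its members are called \emph{negligible}; thus $f\colon x\to y$ is negligible if and only if $\tr(fg)\in\gm$ for all $g\colon y\to x$.
By~(F2), no non-zero identity is negligible, so $\cN$ lies in the radical of~$\cK$ and annihilates every simple functor.
As $\hat{\unit}$ has finite length, $\cN^n(-,\unit)=0$ for large~$n$, and therefore $\cN^n=0$.

In particular, negligible morphisms are $\otimes$-nilpotent.
The converse holds because tensor powers of split epimorphisms onto~$\unit$ are non-zero.
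So $\cN$ is the ideal of Theorem~\ref{Thm:structure}.
The quotient $\bar{\cK}=\cK/\cN$ is $\kappa$-linear and its trace pairings are non-degenerate.
Since $\cN$ is nilpotent, $\cK$ and~$\bar{\cK}$ have the same isomorphism classes and the same indecomposable objects.
\end{Not}

We now construct the almost split triangle ending in the unit.

\begin{Prop}
\label{Prop:triangle}
There is an exact triangle
\begin{equation}
\label{eq:triangle}
\omega\xto{\ \iota\ }v\xto{\ \zeta\ }\unit\xto{\ w\ }\Sigma\omega
\end{equation}
in which $\omega$ is invertible, $\iota$ is negligible, and the image of~$\hat{\zeta}$ is $\cN(-,\unit)$.
\end{Prop}
\begin{proof}
By~(F1), the functor $\cN(-,\unit)$ is the image of a single morphism, and the map from~$\unit$ to its cone is non-zero.
Choose a non-zero component $w\colon\unit\to\nu$ of that map, with $\nu$ indecomposable.
The kernel of~$\hat{w}$ is a proper subfunctor containing $\cN(-,\unit)$, hence equal to it.
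Put $\omega=\Sigma^{-1}\nu$ and complete $w$ to a triangle~\eqref{eq:triangle}.
We make two observations.

First, for every non-zero $g\colon\unit\to x$ there is $f\colon x\to\nu$ with $fg=w$.
Indeed, the fiber $y\to\unit$ of~$g$ is not a split epimorphism, so it is killed by~$w$.

Second, for every non-zero $f\colon x\to\nu$ there is $g\colon\unit\to x$ with $fg=w$.
Indeed, let $s\colon\nu\to z$ be the map to the cone of~$f$, and suppose that $sw\neq0$.
The first observation gives $t\colon z\to\nu$ with $tsw=w$.
Then $1-ts$ is not a unit in the local ring $\End(\nu)$, so $ts$ is a unit.
Thus $s$ is a split monomorphism and $f=0$, a contradiction.

By the second observation, every non-zero $R$-submodule of $\cK(\unit,\nu)$ contains~$w$.
Hence $\cK(\unit,\nu)$ embeds into the injective hull~$I$ of~$\kappa$.
Composition gives a pairing $\cK(x,\nu)\times\cK(\unit,x)\to I$, which is non-degenerate on both sides.
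Writing $\ell(x,y)$ for the length of $\cK(x,y)$ over~$R$, we get $\ell(x,\nu)=\ell(\unit,x)$ from Matlis duality.
Therefore
\[
\ell(x,\nu^\vee\otimes\nu)=\ell(x\otimes\nu,\nu)=\ell(\unit,x\otimes\nu)=\ell(x^\vee,\nu)=\ell(\unit,x^\vee)=\ell(x,\unit)
\]
for all~$x$.
By~(F2), $\unit$ is a summand of $\nu^\vee\otimes\nu$, and this computation shows that the complement is zero.
So $\nu$ and~$\omega$ are invertible.

Finally, $\End(\omega)=R$.
If $\iota$ were not negligible, some composite $g\iota\in R$ would be a unit.
Then $\iota$ would be a split monomorphism and $w$ would vanish.
\end{proof}

%------------------------------------------------------------------------------
\section{The structure of tt-fields}
\label{sec:structure}

We prove Theorem~\ref{Thm:structure} for an arbitrary small field~$\cK$, which suffices by Lemma~\ref{Lem:small}.
The idea is to measure the triangle~\eqref{eq:triangle} with a real-valued dimension.

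\begin{Rec}
\label{Rec:Ver}
We work over an algebraic closure $\bar\kappa$ of~$\kappa$.
For $p>0$, the Verlinde category $\Ver_p$ is the quotient of the category of finite-dimensional $\bar\kappa C_p$-modules by its negligible morphisms.
It is semisimple, and its simple objects are the Jordan blocks $L_1,\ldots,L_{p-1}$.
The Frobenius--Perron dimension, which is additive, multiplicative and invariant under duality, takes the value
\[
[i]=\sin(i\pi/p)/\sin(\pi/p)\ge1
\]
on~$L_i$.
For $p\ge5$ we have $\Sym^nL_2=L_{n+1}$ when $n\le p-2$ and $\Sym^nL_2=0$ beyond that, while $\Lambda^2L_2=\unit$ and $\Lambda^3L_2=0$.
Moreover $L_{p-2}=L_2\otimes L_{p-1}$, where $L_{p-1}$ is invertible with symmetry~$-1$.
See~\cite{EK21}.
We let $\Ver_0$ be the category of super vector spaces, with the total dimension.

We need the following theorem, proved in~\cite{Del02} for $p=0$ and in~\cite[Theorem~1.1]{CEO23} for $p>0$.
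\emph{Let $\cC$ be a semisimple $\bar\kappa$-linear rigid symmetric tensor category, with finite-dimensional morphism spaces and $\End(\unit)=\bar\kappa$.
If the length of $x\potimes{n}$ grows at most exponentially for each~$x$, then there is a faithful linear symmetric monoidal functor $\cC\to\Ver_p$.}
\end{Rec}

\begin{Lem}
\label{Lem:semisimple}
Let $\cC\subseteq\cK$ be a full subcategory that contains~$\unit$ and is closed under finite sums, summands, tensor products and duals.
Suppose that $\cC$ has moderate growth.
Then its image $\bar{\cC}$ in~$\bar{\cK}$ is semisimple abelian and admits a faithful additive symmetric monoidal functor to~$\Ver_p$.
\end{Lem}
\begin{proof}
Let $\cC'$ be either $\bar{\cC}$ or the idempotent-completion of its scalar extension to~$\bar\kappa$.
In both cases $\cC'$ has moderate growth and non-degenerate trace pairings.
We recall the standard reason why a nilpotent $f\in\End_{\cC'}(x)$ has trace zero.
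Otherwise, replacing $f$ by a power, we may assume $\tr(f)\neq0$ and $\tr(f^j)=0$ for all $j\ge2$.
For a permutation~$\sigma$ of the factors of~$x\potimes{n}$, the trace of $\sigma\circ f\potimes{n}$ is the product of the $\tr(f^j)$ over the cycle lengths~$j$ of~$\sigma$.
It is non-zero exactly when $\sigma=1$.
So the $n!$ permutations are linearly independent in $\End(x\potimes{n})$, contradicting moderate growth.

The radical of $\End_{\cC'}(x)$ therefore lies in the kernel of the trace pairing, and vanishes.
By~\cite[Lemma~2]{Jan92}, $\cC'$ is semisimple abelian.
Now apply Recollection~\ref{Rec:Ver} to the scalar extension.
\end{proof}

\begin{Not}
\label{Not:B}
Let $\cB\subseteq\cK$ consist of the summands of finite sums of tensor words in $v$, $v^\vee$, $\omega$ and~$\omega^\vee$.
This category has moderate growth.
Indeed, the morphisms between two words with $m$ letters in total form a module $\cK(v\potimes{i},\omega\potimes{a}\otimes v\potimes{j})$ with $i+j\le m$.
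By~\eqref{eq:triangle}, its length is at most $2^m$ times the supremum of the lengths of the modules $\cK(\omega\potimes{b},\unit)$ for $b\in\mathbf{Z}$.
That supremum is finite by~\eqref{eq:length}, because $\End(\omega\potimes{b})=R$.

By Lemma~\ref{Lem:semisimple}, $\bar{\cB}$ is semisimple and we may choose a faithful symmetric monoidal functor $\Theta\colon\bar{\cB}\to\Ver_p$.
For $y\in\cB$, let $d(y)$ be the Frobenius--Perron dimension of~$\Theta(y)$.
We have $d(y)\ge1$ if $y\neq0$.
Equality holds exactly when $y$ is invertible, since $\unit$ is a summand of $y^\vee\otimes y$.
Finally, for any $y\in\cK$ we put
\[
S(y)=\hat{y}/\cN(-,y)=\bar{\cK}(-,y).
\]
\end{Not}

\begin{Lem}
\label{Lem:layers}
If $y\in\cB$ is indecomposable then the functor $S(y)$ is simple.
For each $n\ge0$ there is an epimorphism $\pi_n\colon v\potimes{n}\to v_n$ in~$\bar{\cB}$, invariant under permutation of the factors, such that
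\begin{equation}
\label{eq:layers}
\cN^n(-,y)/\cN^{n+1}(-,y)\cong S(v_n\otimes y)\qquad\text{for all }y\in\cK.
\end{equation}
We have $v_0=\unit$ and $v_1=v$. If $g\colon x\to v\potimes{n}$ satisfies $\zeta\potimes{n}g=0$ then $\pi_n\,g=0$ in~$\bar{\cK}$.
\end{Lem}
\begin{proof}
Let $y\in\cB$ be indecomposable and let $f\colon x\to y$ be a non-negligible morphism in~$\cK$.
Some composite $fg$ is then non-zero in the division ring $\bar{\cK}(y,y)$.
So $f$ is a split epimorphism and generates~$S(y)$.
This proves the first claim.

By adjunction, $\cN(-,y)$ is the image of $\zeta\otimes y$ for every $y\in\cK$.
By induction, $\cN^n(-,y)$ is the image of $\zeta\potimes{n}\otimes y$.
Hence $\zeta\potimes{n}$ exhibits $\cN^n(-,\unit)/\cN^{n+1}(-,\unit)$ as a quotient of the semisimple functor $S(v\potimes{n})$.
Such a quotient is of the form $S(v_n)$ for a summand $v_n$ of~$v\potimes{n}$, and by Yoneda the quotient map comes from an epimorphism~$\pi_n$.
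The last claim holds by construction, and $\pi_n$ is invariant under permutations because $\zeta\potimes{n}$ is.
The kernel of~$\hat\zeta$ is the image of~$\hat\iota$, which lies in $\cN(-,v)$, so $\pi_1$ is an isomorphism.
We have obtained~\eqref{eq:layers} for $y=\unit$.
The general case follows by precomposing with $-\otimes y^\vee$.
\end{proof}

\begin{Prop}
\label{Prop:count}
The object $\Sigma^{-1}\unit$ belongs to~$\cB$, and
\begin{equation}
\label{eq:count}
\big(2-d(v)\big)\cdot\sum_{n\ge0}d(v_n)=2.
\end{equation}
\end{Prop}
\begin{proof}
Almost all $v_n$ vanish, as $\cN$ is nilpotent.
Let $D=\sum_nd(v_n)$.
Consider the functors of finite length whose composition factors are of the form $S(y)$ with $y\in\cB$.
The rule $S(y)\mapsto d(y)$ extends to a function on these that is additive on exact sequences.
By~\eqref{eq:layers}, it is defined on~$\hat{y}$ for $y\in\cB$ and takes the value $D\cdot d(y)$.
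The triangle~\eqref{eq:triangle} gives an exact sequence
\begin{equation}
\label{eq:five}
0\to S'\to\hat{\omega}\xto{\ \hat\iota\ }\hat{v}\xto{\ \hat\zeta\ }\hat{\unit}\to S(\unit)\to0,
\end{equation}
where $S'$ is the image of $\Sigma^{-1}w$.
Since the image of~$w$ is $S(\unit)$, the functor $S'$ is simple and non-zero at~$\Sigma^{-1}\unit$.
As a composition factor of~$\hat\omega$, it is isomorphic to $S(y)$ for some indecomposable $y\in\cB$.
This forces $y\cong\Sigma^{-1}\unit$, and so $d(y)=1$.
The alternating sum over~\eqref{eq:five} is now $1-D+D\,d(v)-D+1=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:structure}]
By~\eqref{eq:count} we have $d(v)<2$, so $\Theta(v)$ is zero or simple.
Since $[i]>2$ for $3\le i\le p-3$, there are four cases.

If $v=0$, then $v_n=0$ for all $n\ge1$ and we put $h=2$.

If $v$ is invertible, then~\eqref{eq:count} says $\sum_nd(v_n)=2$.
So $v_n=0$ for $n\ge2$ and we put $h=3$.

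Suppose that $p\ge5$ and $\Theta(v)=L_2$.
Each $\Theta(v_n)$ is a quotient of $\Sym^nL_2$.
Summing the identities $[2][i]=[i-1]+[i+1]$ over $1\le i\le p-1$ gives
\[
(2-[2])\cdot\big([1]+\cdots+[p-1]\big)=2.
\]
Comparing with~\eqref{eq:count}, we see that $\Theta(v_n)=\Sym^nL_2$ for every~$n$.
We put $h=p$.

The remaining case, $p\ge5$ and $\Theta(v)=L_{p-2}$, does not occur.
Indeed, $\Sym^2L_{p-2}=\unit$ and $\Sym^3L_{p-2}=0$, so~\eqref{eq:count} would give $2\le(2-[2])(2+[2])$.
This contradicts $[2]\ge2\cos(\pi/5)>\sqrt2$.

In all cases, $v_n$ is indecomposable for $n\le h-2$ and zero for $n\ge h-1$.

\smallbreak
(a) By Lemma~\ref{Lem:layers}, the subfunctors $J_n=\cN^n(-,\unit)$ form a composition series of~$\hat{\unit}$ of length $h-1$.
Let $U$ be a subfunctor contained in~$J_n$ but not in $J_{n+1}=J_n\cN$.
Then $U+J_n\cN=J_n$, and so $U=J_n$ because $\cN$ is nilpotent.
Thus the $J_n$ are the only subfunctors of~$\hat{\unit}$, and Recollection~\ref{Rec:ideals} gives the list of $\otimes$-ideals.
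In particular, the images of two morphisms to~$\unit$ are nested, so one of the morphisms factors through the other.

\smallbreak
(b) The second formula is~\eqref{eq:layers}.
The first is empty if $h=2$, so let $h\ge3$.
As $\omega$ is invertible, the subfunctors of~$\hat\omega$ are the $\cN^n(-,\omega)$.
The kernel of~$\hat\iota$ is simple, so it equals $\cN^{h-2}(-,\omega)$, and therefore $\iota\circ\cN^{h-3}\neq0$.
It follows that $\iota\notin\cN^2$.
We can thus write $\iota=(\zeta\otimes v)\circ c$ with $c\colon\omega\to v\otimes v$ non-negligible.
From $\zeta\potimes{2}c=\zeta\iota=0$ we see that $c$ embeds $\omega$ into the kernel of~$\pi_2$ in~$\bar{\cB}$.
That kernel is simple, since $d(v)^2-d(v_2)=1$.
Hence $v\otimes v\cong v_2\oplus\omega$, which is the first formula when $h=3$.
When $h=p\ge5$, we have shown that $v_n=\Sym^nv$ and $\omega=\Lambda^2v$ in~$\bar{\cB}$.
The formula then comes from the Koszul sequence
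\[
0\to\Lambda^2v\otimes\Sym^{n-1}v\to v\otimes\Sym^nv\to\Sym^{n+1}v\to0\qquad(1\le n\le p-2),
\]
which is exact in~$\bar{\cB}$ because its image under~$\Theta$ is.

For $h\ge3$, the adjoint $\omega\otimes v^\vee\to v$ of~$c$ is a non-zero morphism between simple objects of~$\bar{\cB}$, hence an isomorphism.
So, for every value of~$h$, the objects of~$\cB$ are exactly the finite sums of the $\omega\potimes{a}\otimes v_n$.
If an indecomposable $x\in\cK$ has a non-zero morphism to some $y\in\cB$, then a composition factor of~$\hat{y}$ is non-zero at~$x$, and so $x\in\cB$.
By duality the same holds for morphisms from~$y$.
As $\cB$ is stable under~$\Sigma^{\pm1}$ by Proposition~\ref{Prop:count}, it is a direct factor of the triangulated category~$\cK$.

\smallbreak
(c) Invertible objects have dimension $\pm1$ in~$\kappa$.
If $h=3$, additivity on~\eqref{eq:triangle} reads $\pm1=\pm1+1$ for some choice of signs, which forces $p=3$.

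\smallbreak
(d) This is Lemma~\ref{Lem:semisimple} for $\cC=\cK$.
\end{proof}

\begin{Rem}
The hypothesis in~(c) cannot be dropped for small fields.
Finitely generated free modules over $\FF_2[\epsilon]/(\epsilon^2)$, triangulated as in~\cite{MSS07}, give an example with $p=2$ and $h=3$.
We do not know whether the hypothesis in~(d) is needed.
Note also that Theorem~\ref{Thm:structure} describes the layers of the $\cN$-adic filtration; we do not claim a list of tt-fields up to equivalence.
\end{Rem}

The following consequence lets us ignore the exceptional case in applications.

\begin{Cor}
\label{Cor:two}
Suppose that $p=2$.
Let $f$ be a morphism between invertible objects of~$\cK$ whose cone has dimension zero.
Then $f$ is zero or an isomorphism.
\end{Cor}
\begin{proof}
We may assume that the target of~$f$ is~$\unit$.
If $f$ is not an isomorphism then it is negligible, say $f=\zeta g$.
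If moreover $f\neq0$, then $h=3$ and $g$ is a non-negligible morphism between invertible objects, hence an isomorphism.
The cone of~$f$ is then~$\Sigma\omega$, whose dimension is a unit.
\end{proof}

%------------------------------------------------------------------------------
\section{Examples}
\label{sec:examples}

We now determine which primes have residue fields.

\subsection{Stable homotopy theory}

\begin{Rec}
\label{Rec:Wurgler}
By a theorem of W\"urgler~\cite{Wur86} and of Pazhitnov--Rudyak~\cite{PR85}, a homotopy commutative and associative ring spectrum in which $2=0$ is a wedge of suspensions of~$H\FF_2$.
\end{Rec}

\begin{proof}[Proof of Theorem~\ref{Thm:spectra}]
Existence is classical.
If $p$ is odd or $n\in\{0,\infty\}$, the ring spectrum $K(n)$ is homotopy commutative.
The K\"unneth formula then makes $K(n)_*(-)$ a tt-functor to the tt-field of graded $K(n)_*$-modules.

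Conversely, let $\Phi\colon\SH\to\cF$ be a residue field for $\cP_{2,n}$ with $n>0$.
It does not kill the mod-$2$ Moore spectrum, so $2$ is not invertible in $\End_{\cF}(\unit)$ and the residue characteristic is~$2$.
The Moore spectrum has dimension zero, and Corollary~\ref{Cor:two} gives $2=0$ in $\End_{\cF}(\unit)$.
By Brown representability, $\Phi$ has a right adjoint~$U$, which is lax symmetric monoidal.
Thus $A=U(\unit)$ is a homotopy commutative and associative ring spectrum with $\pi_0A=\End_{\cF}(\unit)$.
By Recollection~\ref{Rec:Wurgler} it has $H\FF_2$ as a summand.
If $X$ is a finite spectrum with $\Phi(X)=0$, then $A^*(X)=0$ by adjunction, and so $H^*(X;\FF_2)=0$.
Hence $\cP_{2,n}\subseteq\cP_{2,\infty}$, which forces $n=\infty$.
\end{proof}

\begin{Exa}
Let $G$ be a finite group.
The primes of $\SH(G)^c$ are the preimages of the $\cP_{p,n}$ under the geometric fixed point functors~\cite{BS17}.
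These functors are retractions of inflation $\SH\to\SH(G)$.
Composing with them in one direction, and with inflation in the other, we see that such a preimage has a residue field if and only if $\cP_{p,n}$ has one.
\end{Exa}

\subsection{Elementary abelian groups}

\begin{Hyp}
\label{Hyp:E}
Let $k$ be a field of characteristic $p>0$ and $E$ a non-trivial elementary abelian $p$-group.
Let $\Phi\colon\stab(kE)\to\cK$ be a tt-functor to a small field that kills the permutation module $k(E/E')$ for every proper subgroup $E'<E$.
We also write $\Phi$ for its composite with the tt-functor $\mathrm{D}_{\mathrm{b}}(kE)\to\stab(kE)$.
\end{Hyp}

\begin{Prop}
\label{Prop:odd}
Under Hypothesis~\ref{Hyp:E}, if $p$ is odd then $E$ has order~$p$.
\end{Prop}
\begin{proof}
Suppose that there are linearly independent homomorphisms $\lambda_1,\lambda_2\colon E\to\FF_p$.
We view them as classes in $H^1(E,k)$, that is, as morphisms $\Sigma^{-1}k\to k$.
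Let $M$ be the module with basis $m_0,m_1,m_2$, where $m_1$ and~$m_2$ are fixed and
\[
g\cdot m_0=m_0+\lambda_1(g)\,m_1+\lambda_2(g)\,m_2.
\]
Let $R=\End_{\cK}(\unit)$, a local $\FF_p$-algebra.
By the triangle associated with $0\to k^2\to M\to k\to0$, a pair $(a_1,a_2)\in R^2$ is of the form $(\rho\,\Phi(m_1),\rho\,\Phi(m_2))$ for some $\rho\colon\Phi(M)\to\unit$ if and only if
\begin{equation}
\label{eq:relation}
a_1\Phi(\lambda_1)+a_2\Phi(\lambda_2)=0.
\end{equation}
By Theorem~\ref{Thm:structure}\,(a), one of the $\Phi(\lambda_i)$ is an $R$-multiple of the other.
After renumbering, \eqref{eq:relation} holds for a pair $(1,c)$.
Fix a corresponding~$\rho$.
We claim that $\rho\potimes{p}$ factors through $\Phi(M\potimes{p})\to\Phi(\Sym^pM)$.

To prove the claim, consider the exact Koszul complex
\[
0\to\Lambda^3M\otimes\Sym^{p-3}M\xto{\partial_3}\Lambda^2M\otimes\Sym^{p-2}M\xto{\partial_2}M\otimes\Sym^{p-1}M\xto{\partial_1}\Sym^pM\to0.
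\]
For $n<p$, the functor $\Sym^n$ is cut out of the $n$th tensor power by the symmetrizer, so $\Phi$ commutes with it.
The retraction~$\rho$ of $\Phi(m_1)$ gives $\Phi(M)=\unit\oplus y$, and so $\Phi(\Sym^nM)=\bigoplus_{j\le n}\Sym^jy$ for $n<p$.
Hence $\Phi$ sends multiplication by~$m_1$, from $\Sym^{p-3}M$ to $\Sym^{p-2}M$, to a split monomorphism.
Now $\Lambda^3M\cong k$, and this multiplication is $\partial_3$ followed by the equivariant map $m_1\wedge-$ on the first factor.
So $\Phi(\partial_3)$ is a split monomorphism as well.
Consequently $\Phi$ sends the projection of $\Lambda^2M\otimes\Sym^{p-2}M$ onto $Z=\Ker(\partial_1)$ to a split epimorphism.

Being invariant under permutations, $\rho\potimes{p}$ descends to a morphism $\rho'\colon\Phi(M\otimes\Sym^{p-1}M)\to\unit$.
The source of~$\partial_2$ is a direct summand of~$M\potimes{p}$, and up to sign $\partial_2$ is induced by $1-\sigma$, where $\sigma$ exchanges the first two factors.
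So $\rho'\,\Phi(\partial_2)=0$.
By the previous paragraph, $\rho'$ vanishes on~$\Phi(Z)$.
It therefore factors through~$\Phi(\partial_1)$, which proves the claim.

The matrices of the action on~$M$ have entries in~$\FF_p$.
Hence $m_i\mapsto m_i^p$ defines a $kE$-linear map $M\to\Sym^pM$.
Composing with the factorization just obtained, we get a morphism $\Phi(M)\to\unit$ whose value on~$\Phi(m_i)$ is $(\rho\,\Phi(m_i))^p$ for $i=1,2$.
So~\eqref{eq:relation} also holds for $(1,c^p)$, and therefore
\[
\prod_{j\in\FF_p}(c-j)\cdot\Phi(\lambda_2)=(c^p-c)\cdot\Phi(\lambda_2)=0.
\]
At most one of the factors $c-j$ is a non-unit, so $(c-j)\,\Phi(\lambda_2)=0$ for some $j\in\FF_p$.
Thus $\Phi$ kills the non-zero homomorphism $\lambda=\lambda_1+j\lambda_2\colon E\to\FF_p$.

Let $N$ be the extension of $k$ by~$k$ with class~$\lambda$.
Then $\Phi(N)\cong\unit\oplus\unit$, and so $\Phi(\Sym^{p-1}N)\cong\unit^{\oplus p}$ is non-zero.
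But $\Sym^{p-1}N\cong k(E/\Ker\lambda)$, contradicting Hypothesis~\ref{Hyp:E}.
\end{proof}

At the prime~$2$ the obstruction is a Steenrod square.
The identity behind the next lemma is known from the study of Carlson's productive classes~\cite{Lan12,Yal11}.
We include its short proof.

\begin{Lem}
\label{Lem:square}
Under Hypothesis~\ref{Hyp:E}, let $p=2$ and $f\in H^n(E,k)$.
If $\Phi(f)=0$ then $\Phi(\Sq^{n-1}f)=0$, where $\Sq^{n-1}f$ is the class of the cup-one square $f\cup_1f$.
\end{Lem}
\begin{proof}
Let $W$ be a projective resolution of~$k$, and represent $f$ by a chain map $W\to\Sigma^nk$.
Let $X=\Sigma^nk\oplus\Sigma W$ be its cone, with inclusion $i\colon\Sigma^nk\to X$ and projection $q\colon X\to\Sigma W$.
Choose a null-homotopy~$s$ of $1+\sigma$ on the resolution $W\otimes W$, where $\sigma$ is the symmetry.
By definition of the cup-one product, the cocycle $\theta=(f\otimes f)\,s$ represents $\Sq^{n-1}f$.
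With respect to the decompositions
\[
W\otimes X=\Sigma^nW\oplus\Sigma(W\otimes W)\qquad\text{and}\qquad\Sigma^nX=\Sigma^{2n}k\oplus\Sigma^{n+1}W,
\]
the boundary of the homotopy
\[
\begin{pmatrix}0&0\\1&(f\otimes1)s\end{pmatrix}
\qquad\text{is}\qquad
\begin{pmatrix}f&\theta\\0&f\otimes1\end{pmatrix}.
\]
The diagonal part of this matrix is $f\otimes X$.
So $f\otimes X=\Sigma^ni\circ\theta\circ(W\otimes q)$ in the derived category.
If $\Phi(f)=0$, then $\Phi$ kills the left-hand side, $\Phi(i)$ is a split monomorphism and $\Phi(q)$ is a split epimorphism.
Hence $\Phi(\theta)=0$.
\end{proof}

\begin{Prop}
\label{Prop:even}
Under Hypothesis~\ref{Hyp:E}, if $p=2$ and $k$ is perfect then $\Ker(\Phi)$ is the generic point of $\Spc(\stab(kE))$.
\end{Prop}
\begin{proof}
Write $H^*(E,k)=k[x_1,\ldots,x_r]$, where the $x_i$ form a basis of $H^1(E,\FF_2)$.
The cone of a homogeneous class has dimension $\pm1\pm1=0$.
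By Corollary~\ref{Cor:two}, $\Phi$ sends each such class to zero or to an isomorphism.
So the classes sent to zero span a homogeneous prime ideal~$\gq$, which is the point of $\Proj H^*(E,k)$ corresponding to~$\Ker(\Phi)$.
We must show that $\gq=0$.

The operation $\Sq^{n-1}$ on $H^n(E,k)$ is additive and squares scalars.
Applying the Cartan formula to monomials, we find
\[
\Sq^{n-1}f=\sum_i(\partial f/\partial x_i)^2\,x_i.
\]
Let $L$ be the fraction field of $k[x_1,\ldots,x_r]/\gq$ and let $a\in L^r$ be the image of $(x_1,\ldots,x_r)$.
Let $N\subseteq L^r$ be spanned by the gradients at~$a$ of the homogeneous elements of~$\gq$.
Its orthogonal~$N^\perp$ consists of the vectors $\delta(a)$, for $\delta$ a $k$-derivation of~$L$.
As $k$ is perfect, $\dim N$ is the height of~$\gq$.
By Lemma~\ref{Lem:square}, every homogeneous $f\in\gq$ satisfies the first of the equations
\[
\sum_i\Big(\frac{\partial f}{\partial x_i}(a)\Big)^2a_i=0,
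\qquad\qquad
\sum_i\Big(\frac{\partial f}{\partial x_i}(a)\Big)^2\delta(a_i)=0.
\]
The second follows because derivations kill squares.
Let $N^{(2)}$ be spanned by the coordinatewise squares of the vectors in~$N$.
The equations say that $a\perp N^{(2)}$ and that $N^{(2)}\subseteq N$.
The reduced echelon basis of $N^{(2)}$ is obtained by squaring the entries of that of~$N$.
Hence $N^{(2)}=N$, and this basis has entries in~$\FF_2$.

If $\gq\neq0$, it follows that $\gq$ contains a non-zero class $\lambda\in H^1(E,\FF_2)$.
The cone of~$\lambda$ is a suspension of $k(E/\Ker\lambda)$, so $\Phi(\lambda)$ is an isomorphism by Hypothesis~\ref{Hyp:E}.
This is a contradiction.
\end{proof}

\subsection{Finite groups}

We pass from a group to its subgroups by extending the field.

\begin{Lem}
\label{Lem:lift}
Let $\Psi\colon\stab(kG)\to\cK$ be a tt-functor to a small field.
There are a subgroup $E\le G$ and a tt-functor~$\Phi$ from $\stab(kE)$ to some small field, satisfying Hypothesis~\ref{Hyp:E}, such that $\Ker(\Psi)$ is the preimage of $\Ker(\Phi)$ under restriction.
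\end{Lem}
\begin{proof}
The modules $k(G/E)$, for $E$ elementary abelian, generate $\stab(kG)$ as a thick $\otimes$-ideal~\cite{Car00}.
Choose such an~$E$ of minimal order with $B=\Psi(k(G/E))\neq0$.
It is non-trivial because $kG$ is projective.
The object $k(G/E)$ is a commutative separable algebra.
Its category of modules in $\stab(kG)$ is $\stab(kE)$, with extension of scalars given by restriction and the forgetful functor by induction~\cite{Bal15}.

Let $\cL$ be the category of $B$-modules in~$\cK$.
By~\cite[Theorem~4.1]{Bal11} and~\cite[\S\,1]{Bal14}, it is an idempotent-complete tt-category, except perhaps for the octahedral axiom, in which a triangle is exact if and only if it is exact in~$\cK$.
Thus $\Psi$ induces a tt-functor $\stab(kE)\to\cL$.
Every $B$-module is a summand of a free one.
Hence $\cL$ is rigid, and a subfunctor of $\cL(-,M)$ is determined by its restriction to free modules, which is a subfunctor of $\cK(-,M)$.
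So $\cL$ satisfies~(F1).
In particular $R'=\End_{\cL}(B)$ is artinian.
Choose a primitive idempotent $e\in R'$ and let $\cL_e$ be the corresponding factor of~$\cL$.
We check that $\cL_e$ satisfies~(F2).

The group $\Gamma=N_G(E)/E$ acts on~$B$.
The $G$-orbits in $G/E\times G/E$ are the graphs of the elements of~$\Gamma$, together with orbits $G/E'$ for proper subgroups $E'<E$.
By minimality, $\Psi$ kills each $k(G/E')$.
So $B\otimes B\cong\prod_{\gamma\in\Gamma}B$, where the component at~$\gamma$ is the multiplication twisted by~$\gamma$.
For every $B$-module~$M$, the free module $B\otimes M$ is therefore the sum of the twists ${}^\gamma M$.
If $M\neq0$, then $B\otimes M$ has an endomorphism of trace one, by~(F2) in~$\cK$.
Summing the traces of its diagonal entries gives $1=\sum_\gamma\gamma(t_\gamma)$, where each $t_\gamma\in R'$ is the trace of an endomorphism of~$M$.
One of the $t_\gamma$ is not nilpotent.
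If $M$ lies in~$\cL_e$, this $t_\gamma$ belongs to the artinian local ring~$eR'$ and is a unit there.
This proves~(F2).

Let $\Phi\colon\stab(kE)\to\cL_e$ be the resulting tt-functor.
For $E'<E$ it kills $k(E/E')$, because $\Psi$ kills the induced module $k(G/E')$.
It sends the restriction of $x\in\stab(kG)$ to $eB\otimes\Psi(x)$, which vanishes if and only if $\Psi(x)$ does.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:groups}]
A residue field restricts to a tt-functor from $\stab(kG)$ to a small field.
By Lemma~\ref{Lem:lift} and Propositions~\ref{Prop:odd} and~\ref{Prop:even}, its kernel is one of the listed primes.

For the converse we may restrict to~$E$ and assume $G=E$.
If $E$ has order~$p$, then $\Stab(kE)$ is itself a tt-field~\cite[\S\,5]{BKS19}.
If $p=2$, let $\cF$ be the finite localization of $\Stab(kE)$ that inverts all non-zero homogeneous elements of $H^*(E,k)$.
The compact objects it kills are those of~$\cP(E)$.
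The category $\cF$ is generated by its unit, whose graded endomorphism ring is the graded fraction field of the polynomial ring $H^*(E,k)$; see~\cite[\S\,3]{Bal10b}.
So every object of~$\cF$ is a coproduct of suspensions of the unit, and $\cF$ is a tt-field.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:density}]
In $\Spc(\SH^c)$, the singleton $\{\cP_{2,1}\}$ is the difference of the supports of two finite $2$-torsion spectra, of types $1$ and~$2$.
It is therefore patch-open, and it has no residue field by Theorem~\ref{Thm:spectra}.
If $G$ has $p$-rank at least two, then $\Proj H^*(G,k)$ has infinitely many closed points.
By Theorem~\ref{Thm:groups}, one of them has no residue field.
That point is the support of a finite-dimensional module, so it is patch-open.
The module is killed by every functor as in the statement, since such a functor is a residue field for its kernel.
In both cases, the failure of nilpotence detection follows from the main theorem of~\cite{BG25}.
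\end{proof}

\begin{Exa}
Let $p$ be odd, and localize $\Stab(k(C_p\times C_p))$ at the generic point of its spectrum.
The result is a non-zero big tt-category with a single prime, and it admits no coproduct-preserving tt-functor to any tt-field.
This holds over every field~$k$ of characteristic~$p$, as perfectness was only used in Proposition~\ref{Prop:even}.
\end{Exa}

\begin{Exa}
The algebra $kE\cong k[t_1,\ldots,t_r]/(t_1^p,\ldots,t_r^p)$ has a second Hopf structure, in which the $t_i$ are primitive; see~\cite{CI17}.
The two tensor products on $\stab(kE)$ have the same primes.
For the second one, every prime is given by a $\pi$-point $K[t]/(t^p)\to KE$, over some extension $K/k$, that sends $t$ to a linear form in the~$t_i$.
This is a map of Hopf algebras, so every prime has a residue field.
For the first tensor product, and $k$ perfect, only finitely many primes have one.
The existence of residue fields thus depends on the tensor product itself, and cannot be read off from the triangulated category and its supports.
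\end{Exa}

%------------------------------------------------------------------------------
\end{document}
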